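\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\SSp}{SS}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\Osupp}{\mathcal O\text{-}\!\supp}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}

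\begin{document}

\title[Wave Front Sets of Induced Representations]{Wave Front Sets of Induced Representations of Real Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E45, 22E46, 22D30, 43A85}
\keywords{Wave Front Set, Singular Spectrum, Induced Representation, Real Algebraic Group, Orbit Method}

\begin{abstract}
Let $H\subset G$ be real linear algebraic groups. We attach a finite union of coadjoint orbits to every irreducible unitary representation of $H$. For every unitary representation $\tau$ of $H$, we prove that the wave front set and the singular spectrum of $\Ind_H^G\tau$ equal the asymptotic cone of the set induced from the orbits attached to the support of $\tau$. This replaces a lower bound of Harris, He, and \'Olafsson by an exact formula. When $H=G$, it removes both reductivity and temperedness from their description of wave front sets. For arbitrary closed subgroups of Lie groups no formula of this kind exists, and we give a necessary and sufficient condition instead.
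\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Lie group with Lie algebra $\fg$, and let $(\pi,V)$ be a nonzero unitary representation of $G$. The \emph{wave front set} and the \emph{singular spectrum}
$$\WF(\pi)=\overline{\bigcup_{u,v\in V}\WF_e(\pi(g)u,v)},\qquad \SSp(\pi)=\overline{\bigcup_{u,v\in V}\SSp_e(\pi(g)u,v)}$$
record the directions in which matrix coefficients fail to be smooth, respectively analytic, at the identity. They go back to Howe \cite{How} and Kashiwara--Vergne \cite{KV}. We follow the definitions of \cite[Section 2]{HHO}, except that we divide by $i$. Thus both sets are closed invariant cones in $\fg^*$ containing $0$, and $e^{i\xi(X)}$ has frequency $\xi$. The \emph{asymptotic cone} $\AC(S)$ of a nonempty set $S\subset\fg^*$ consists of the $\xi$ with $\liminf_{t\to\infty}t^{-1}\dist(t\xi,S)=0$.

Let $H\subset G$ be a closed subgroup and let $q\colon\fg^*\to\fh^*$ be the restriction map. Harris, He, and \'Olafsson proved two theorems in \cite{HHO}. The first is the inclusion
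\begin{equation}\label{eq:HHO1}
\WF(\Ind_H^G\tau)\supset\overline{\Ad^*(G)\cdot q^{-1}(\WF(\tau))}
\end{equation}
and its analogue for $\SSp$. The second is the formula
\begin{equation}\label{eq:HHO2}
\WF(\pi)=\SSp(\pi)=\AC(\Osupp\pi),\qquad \Osupp\pi=\bigcup_{\sigma\in\supp\pi}\cO_\sigma,
\end{equation}
for tempered representations of a real reductive algebraic group. Here $\supp\pi$ is the set of irreducible representations weakly contained in $\pi$, and $\cO_\sigma$ is the finite union of coadjoint orbits of Duflo and Rossmann.

Harris and Weich \cite{HW} showed that \eqref{eq:HHO1} is an equality in three cases: when $G/H$ is compact; when $\tau$ is trivial and $G/H$ has an invariant density; and when $\tau$ is finite dimensional, $G$ and $\fh$ are algebraic, and semisimple elements are dense in $\fh$. They also showed that it can be strict, already for a character of a unipotent subgroup of $\operatorname{SL}(2,\R)$. Harris \cite{Ha} and Harris--Oshima \cite{HO} obtained partial extensions of \eqref{eq:HHO2} to nontempered representations. Budde and Weich \cite{BW} proved \eqref{eq:HHO2} for simply connected nilpotent groups, and expressed the hope that it would extend to real linear algebraic groups.

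We give one formula that answers both questions. By a \emph{real algebraic group} we mean an open subgroup of the real points of a linear algebraic group, and inclusions between such groups are algebraic.

\begin{theorem}\label{main}
Let $H$ be a real algebraic group. One can attach to every $\sigma\in\widehat H$ a finite union $\cO_\sigma$ of coadjoint orbits so that, for every real algebraic group $G\supset H$ and every unitary representation $\tau$ of $H$,
$$\WF(\Ind_H^G\tau)=\SSp(\Ind_H^G\tau)=\AC\bigl(\Ad^*(G)\cdot q^{-1}(\Osupp\tau)\bigr).$$
\end{theorem}

The formula does not determine the sets $\cO_\sigma$ uniquely, and in general our construction of them involves a compactness argument. In the familiar cases they can be made explicit. If $H$ is unipotent, $\cO_\sigma$ is Kirillov's orbit. If $H$ is reductive and $\sigma$ is tempered with regular infinitesimal character, one may take the Duflo--Rossmann orbit. For singular tempered $\sigma$ one may take a nearby regular orbit (Proposition \ref{tempered}).

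The case $H=G$ of the theorem reads as follows.

\begin{corollary}
Formula \eqref{eq:HHO2} holds for every unitary representation of every real algebraic group.
\end{corollary}

The theorem also gives equality in \eqref{eq:HHO1} for a large class of infinite dimensional $\tau$, with no assumption on $G/H$.

\begin{corollary}\label{equality}
Let $H\subset G$ be real algebraic groups with $H$ reductive. If $\tau$ is irreducible, or more generally if the infinitesimal characters in $\supp\tau$ form a bounded set, then \eqref{eq:HHO1} is an equality.
\end{corollary}

For general closed subgroups, Theorem \ref{main} fails however the $\cO_\sigma$ are chosen (Section \ref{sec:nonalg}). The following criterion holds without any hypothesis.

\begin{theorem}\label{general}
Let $H$ be a closed subgroup of a Lie group $G$, and let $\tau$ be a unitary representation of $H$. Then $\WF(\Ind_H^G\tau)=\SSp(\Ind_H^G\tau)$. A point $\xi$ lies in this set if and only if there are $t_n\to\infty$, $g_n\in G$, and unit vectors $w_n$ such that, for every $a>0$,
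$$\sup\bigl\|\tau\bigl(g_n^{-1}\exp(X/t_n)g_n\bigr)w_n-e^{i\xi(X)}w_n\bigr\|\longrightarrow0.$$
The supremum is over all $X\in\fg$ with $|X|\le a$ and $\exp(X/t_n)\in g_nHg_n^{-1}$.
\end{theorem}

The elements $g_n$ distort the norm on $\fh$ arbitrarily. To pass from Theorem \ref{general} to Theorem \ref{main}, we must therefore locate the approximate eigenvectors of irreducible representations with respect to very degenerate norms. For semisimple groups this requires an estimate with bounded error, which occupies Sections \ref{sec:geom}--\ref{sec:orbits}.

Several ideas come from earlier work. Approximate eigenvectors are the microlocalized vectors of Nelson and Venkatesh \cite{NV}, and our boxes are real analogues of the lattices in Howe's Kirillov theory \cite{How2}. Section \ref{sec:ind} uses the distribution vectors of \cite{HHO}. Section \ref{sec:upper} uses the norm functions of Kempf and Ness \cite{KN}, \cite{RS}. Moving along an $\mathfrak{sl}_2$-triple in Section \ref{sec:lower} is modeled on $p$-adic arguments of M\oe glin--Waldspurger \cite{MW} and DeBacker \cite{De}. The reduction to semisimple groups is the Mackey analysis used by Duflo \cite{Du2}; Budde and Weich use a similar induction for nilpotent groups.

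\section{Localized Vectors and the Wave Front Set}\label{sec:loc}

We write $e^X$ for $\exp X$, and $gX$, $g\xi$ for the adjoint and coadjoint actions. To express uniformity we work with sequences. Groups, representations, vectors, and parameters may all depend on an index $n$, which we suppress. The dimensions of the groups stay bounded. Limits and the symbols $O$ and $o$ refer to a fixed free ultrafilter. Thus bounded sequences of numbers converge, and a choice among finitely many cases may be assumed independent of $n$. We write $a\gg b$ for $b=o(a)$. The letters $c,C$ denote positive constants independent of $n$. Note that a quantity which is $o(R)$ for every sufficiently slow $R\to\infty$ is bounded.

\begin{definition}
A \emph{box} $b$ on $\fg$ consists of a center $\xi\in\fg^*$ and a Euclidean norm $|\cdot|_b$ on $\fg$, with dual norm $|\cdot|_b^*$. Its \emph{defect} $\kappa(b)$ is the least $\kappa$ such that
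$$|[X,Y]|_b\le\kappa|X|_b|Y|_b,\qquad |\xi([X,Y])|\le\kappa|X|_b|Y|_b.$$
A sequence of boxes is \emph{flat} if $\kappa(b)\to0$. If $\fg$ is fixed and has a fixed norm $|\cdot|$, the sequence is \emph{small} if $|X|=o(|X|_b)$ uniformly in $X$. For $S\subset\fg^*$, put $\dist(b,S)=\inf_{\eta\in S}|\xi-\eta|^*_b$.
\end{definition}

Given a unitary representation $\pi$, put
$$P_\xi(X)=-i\,d\pi(X)-\xi(X),\quad U(X)=e^{-i\xi(X)}\pi(e^X),\quad U(\varphi)=\int\varphi(X)U(X)\,dX.$$
We identify $\fg$ with $\R^d$ by a $|\cdot|_b$-orthonormal basis $X_1,\dots,X_d$, and set $P_j=P_\xi(X_j)$ and $P_0=1$. Define
$$\rho(\pi,b)=\inf\Bigl\{\Bigl(\sum_{j\ge1}\|P_jv\|^2\Bigr)^{1/2}: v\in V^\infty,\ \|v\|=1\Bigr\},\qquad D_b=\sum_{j\ge0}P_j^2.$$
The operator $D_b$ is essentially self-adjoint, and $V^\infty$ is the intersection of the domains of its powers \cite{Ne}. The bottom of its spectrum is $1+\rho^2$. The number $\rho(\pi,b)$ is invariant under conjugation of $b$ and is $1$-Lipschitz in $\xi$. Moving the center by $o(1)$ in the norm $|\cdot|_b^*$ preserves flatness.

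The formula for the differential of $\exp$ gives
\begin{equation}\label{eq:deriv}
P_\xi(Y)U(X)=\bigl(-i\partial_Z+\xi(Z-Y)\bigr)U(X),\qquad Z=\frac{\ad X}{e^{\ad X}-1}Y.
\end{equation}
The same holds for $U(X)P_\xi(Y)$, with $-X$ in the definition of $Z$. For flat $b$, the Campbell--Hausdorff formula gives
\begin{equation}\label{eq:bch}
e^Xe^Y=e^Z,\qquad Z=X+Y+o(1),\qquad \xi(Z)=\xi(X+Y)+o(1),
\end{equation}
where the errors tend to zero with all derivatives on bounded sets.

\begin{lemma}\label{basic}
For flat $b$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\rho(\pi,b)\to0$.
\item There are unit vectors $v$ such that the mean of $\|U(X)v-v\|^2$ over $|X|_b\le1$ tends to $0$.
\item There are smooth unit vectors $v$ with $P_{j_1}\cdots P_{j_k}v\to0$ for every fixed $k\ge1$ and $j_1,\dots,j_k\ge1$.
\end{enumerate}
If $\kappa(b)$ and $\rho(\pi,b)$ are merely bounded, there are smooth unit vectors $v$ for which each $P_{j_1}\cdots P_{j_k}v$ is bounded.
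\end{lemma}

\begin{proof}
Clearly (c) implies (a). Since $\|U(X)v-v\|\le\|P_\xi(X)v\|$, (a) implies (b). Assume (b), and fix a test function $\varphi$ on the unit ball with integral one. Then $U(\varphi)v-v\to0$. By \eqref{eq:deriv}, $P_{j_1}\cdots P_{j_k}U(\varphi)=U(\varphi')$, where $\varphi'$ tends uniformly to a multiple of a derivative of $\varphi$. That derivative has integral zero, so $U(\varphi')v\to0$. For the last claim use the same smoothing, with $\varphi\geq 0$ supported in a sufficiently small fixed ball.
\end{proof}

\begin{proposition}\label{criterion}
Fix $G$, $\pi$, and a Euclidean norm on $\fg$. Let $b_t(\xi)$ be the box with center $t\xi$ and norm $t|\cdot|$. Then
$$\WF(\pi)=\SSp(\pi)=\{\xi:\liminf_{t\to\infty}\rho(\pi,b_t(\xi))=0\}.$$
\end{proposition}

\begin{proof}
The right side is closed and contains $0$, and $\kappa(b_t(\xi))=O(1/t)$. Suppose $\xi\notin\WF(\pi)$. By Howe's criterion \cite[Proposition 2.4, Lemma 2.5]{HHO}, for a cutoff $\varphi$ equal to one near $0$, the norm of $\int\varphi(X)e^{-it\eta(X)}\pi(e^X)\,dX$ decays rapidly in $t$, uniformly for $\eta$ near $\xi$. Integrate against $t^da(\eta)\,d\eta$, where $a$ is a bump function with $a(\xi)\ne0$. We find that $\int\varphi(X/t)\widehat a(X)\pi(e^{X/t})\,dX$ tends to zero in norm. On vectors as in Lemma \ref{basic}(c), this operator would tend to the scalar $(2\pi)^da(\xi)$. So the right side is contained in $\WF(\pi)\subset\SSp(\pi)$.

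Now suppose $\xi$ is not in the right side. For $\eta$ near $\xi$, large $t$, and smooth $u$,
\begin{equation}\label{eq:ell}
\|u\|\le Ct^{-1}\max_j\|P_{t\eta}(X_j)u\|,
\end{equation}
where now the $X_j$ are a fixed basis. Put $f(e^X)=e^{-t|X|^2-it\eta(X)}$. By \cite[Definition 2.2]{HHO}, it suffices to show that $\|\pi(\varphi f)\|$ decays exponentially. At an exponentially small cost we may replace $\varphi$ by a cutoff $\varphi_N$ whose right invariant derivatives of order $k\le N$ are bounded by $(CN)^k$; see \cite[Sections 1.4 and 8.6]{Hor}.

A product of $N$ operators $P_{t\eta}(X_{j_l})$, applied to $\pi(\varphi_Nf)$, replaces $\varphi_Nf$ by $(-i)^N\partial_{s_1}\cdots\partial_{s_N}$ at $s=0$ of
$$e^{-it\eta(\sum s_lX_{j_l})}(\varphi_Nf)\bigl(e^{-s_NX_{j_N}}\cdots e^{-s_1X_{j_1}}e^X\bigr).$$
For complex $s_l$ with $|s_l|\le\delta/N$, the logarithm of the argument is $X-\sum s_lX_{j_l}+O(\delta|X|+\delta^2)$. Without the cutoff, the expression is therefore holomorphic on this polydisc and bounded by $e^{Ct\delta^2}$. By Cauchy's estimate and the Leibniz rule, the derivative is at most $(CN/\delta)^Ne^{Ct\delta^2}$. Take $N=\lfloor\delta^2t\rfloor$ and apply \eqref{eq:ell} $N$ times. This gives $\|\pi(\varphi_Nf)\|\le C(C\delta)^N$, which decays exponentially when $\delta$ is small.
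\end{proof}

We end this section with three tools.

\begin{lemma}\label{small}
Let $b$ be flat.
\begin{enumerate}[(a)]
\item Suppose $\fg$ acts on a space $F$ of bounded dimension, and the eigenvalues of $X$ are $o(|X|_b)$. Then $F$ has a Euclidean norm in which the operator norm of $X$ is $o(|X|_b)$.
\item If $\fg$ is fixed and semisimple, then a conjugate of $b$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the infimum of the norms of the conjugates of $(X_1,\dots,X_d)$ in $\operatorname{End}(F)^d$, respectively $\fg^d$. If $m\not\to0$, take a conjugate of norm at most $2m$, divide by $m$, and pass to the limit. We obtain a commuting tuple of nilpotent elements, all of whose conjugates have norm at least one. But such a tuple lies in the nilradical of a parabolic subalgebra, so it has conjugates tending to zero.
\end{proof}

\begin{lemma}\label{change}
Let $b$ be flat with $\rho(\pi,b)\to0$. Let $J$ be a closed, injective, densely defined operator from $V$ to a Hilbert space, with invariant domain. Suppose $\|J\pi(e^X)v\|\le(1+o(1))\|Jv\|$ uniformly in $v$ and $|X|_b\le1$. Then there are vectors $v$ with $\|Jv\|=1$ such that the mean of $\|J(U(X)v-v)\|^2$ over $|X|_b\le1$ tends to $0$. There are also smooth vectors $v$ with $\|Jv\|=1$ and $JP_jv\to0$ for $j\ge1$.
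\end{lemma}

\begin{proof}
Put $B=|J|$ and $u(z)=B^zU(X)B^{-z}$, where $|X|_b\le 1$. By hypothesis $\|u(z)\|\le1+o(1)$ on $\operatorname{Re}z=1$. Taking adjoints gives the same bound on $\operatorname{Re}z=-1$. By the three lines theorem, applied to vectors with compact spectral support for $\log B$, the function $u$ is holomorphic and satisfies this bound in between. Since $u(is)$ is unitary, Parseval's identity on circles about $is$ gives $u'(is)\to0$ in norm, uniformly in $s$. Hence $\|[B^{is},U(X)]\|=o(|s|)$.

Take a real test function $f$ with $\int f^2=1$, and put $f_t=\delta^{-1/2}f((\log B-t)/\delta)$. By the spectral theorem and Plancherel's formula,
$$\int\|f_tv\|^2dt=\|v\|^2,\qquad\int\|[f_t,U(X)]v\|^2dt=o(\delta^{-2})\|v\|^2.$$
Let $\delta\to0$ slowly. If $v$ satisfies Lemma \ref{basic}(b), then so does $v'=f_tv/\|f_tv\|$ for some $t$. Rescale $J$ so that $t=0$. Then $B^2v'-v'\to0$, and
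$$\|J(U(X)v'-v')\|^2\le2+o(1)-2\operatorname{Re}(U(X)v',B^2v')=\|U(X)v'-v'\|^2+o(1).$$
For the last claim, smooth $v'$ as in Lemma \ref{basic}.
\end{proof}

\begin{lemma}\label{calculus}
Fix an even integer $N>0$, a number $\epsilon>0$, and a compact set of positive definite real quadratic forms $Q$ on $\R^{d+1}$. Put $D=D_b$ and $D_Q=\sum_{i,j\geq0} Q_{ij}P_iP_j$. If $\kappa(b)$ is small enough, the following hold.
\begin{enumerate}[(a)]
\item The operators $D^kP_iP_jD^{-k-1}$ with $|k|\le N$ have bounded norm.
\item For every unit vector $u$ there is a probability measure $\mu$ on $\R^d$ such that $(D^{-1}u,u)$ and all $(D^{N/2}D_Q^{-N}D^{N/2}u,u)$ are within $\epsilon$ of
$$\int\frac{d\mu(z)}{1+|z|^2}\quad\text{and}\quad\int\Bigl(\frac{1+|z|^2}{Q(1,z)}\Bigr)^Nd\mu(z),\quad\text{respectively.}$$
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat a flat sequence. Each $[P_i,P_j]$ is a combination of $P_0,\dots,P_d$ with coefficients $O(\kappa)$. Summing over the words $P_\alpha$ of length $k$ in $P_0,\dots,P_d$, we get
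$$\sum\|P_\alpha v\|^2=(D^kv,v)+O(\kappa)\sum\|P_\alpha v\|^2.$$
This proves (a) for $k\ge0$, and adjoints give it for $k<0$. It also shows that $A_{ij}=D^kP_iP_jD^{-k-1}$ is independent of $k$ modulo $O(\kappa)$.

Work in the $C^*$-algebra of bounded sequences of operators modulo null sequences. There the $A_{ij}$ are self-adjoint, commute, and satisfy $A_{ij}=A_{ji}$, $A_{ij}A_{kl}=A_{ik}A_{jl}$, and $\sum A_{ii}=1$. So their joint spectrum lies in the set $\R P^d$ of rank one projections. The sequence $u$ defines a state, hence a probability measure on $\R P^d$. The operator $D^{-N/2}D_Q^ND^{-N/2}$ represents the positive invertible element $(\sum Q_{ij}A_{ij})^N$. Invert it, and approximate the measure by one on the dense affine chart $\R^d$.
\end{proof}

\section{Localized Vectors in Induced Representations}\label{sec:ind}

Theorem \ref{general} follows from Proposition \ref{criterion} and the next result, applied to $b_t(\xi)$.

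\begin{proposition}\label{induce}
Let $H\subset G$ be closed, let $\tau$ be a unitary representation of $H$, and let $b$ be flat on $\fg$. Then $\rho(\Ind_H^G\tau,b)\to0$ if and only if there are $g\in G$ and unit vectors $w$ such that, for every fixed $a$,
\begin{equation}\label{eq:star}
\sup\{\|\tau(g^{-1}e^Xg)w-e^{i\xi(X)}w\|:|X|_b\le a,\ e^X\in gHg^{-1}\}\to0.
\end{equation}
\end{proposition}

\begin{proof}
Realize $\Ind_H^G\tau$ on half densities on $G/H$ with values in the bundle defined by $\tau$. Suppose $\rho\to0$, and take a smooth vector $F$ as in Lemma \ref{basic}(c). By \eqref{eq:deriv}, the function $X\mapsto U(X)F-F$ tends to zero with all derivatives on bounded sets. Apply the Sobolev inequality in $X$ at each point of $G/H$. This gives
$$\int_{G/H}\sup_{|X|_b\le a}|U(X)F-F|^2\to0$$
for fixed $a$, hence also when $a\to\infty$ slowly. Choose a point $gH$ where $F\ne0$ and the integrand is $o(|F|^2)$. An element $e^X$ fixing $gH$ acts on the fiber by a positive multiple of $\tau(g^{-1}e^Xg)$. So the normalized value of $F$ there satisfies \eqref{eq:star}.

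Conversely, assume \eqref{eq:star}. After conjugating $b$, we have $g=1$. Dividing the norm of $b$ by a number tending slowly to infinity preserves both flatness and \eqref{eq:star}. It therefore suffices to prove that $\rho$ is bounded.

Fix a positive $(-\frac12)$-density $\omega$ at the point $H$. For $\varphi$ supported in the unit ball, let $F_\varphi$ be the push forward of
$$\varphi(X)e^{-i\xi(X)}\,e^X\cdot(w\otimes\omega)\,dX$$
under the submersion $X\mapsto e^XH$. This is $U(\varphi)$ applied to the distribution vector of \cite[Section 4]{HHO}. Let $F^0_\varphi$ be the same object for trivial $\tau$ and $\xi=0$. Pointwise we have $|F_\varphi|\le F^0_{|\varphi|}$. By \eqref{eq:star} and \eqref{eq:bch}, the unit vectors $e^{-i\xi(X)}e^X\cdot w$ vary by $o(1)$ on each fiber of the submersion. Hence $|F_\varphi|\ge(1-o(1))F_\varphi^0$ when $\varphi\ge0$.

Fix a nonzero test function $\varphi\ge0$. By \eqref{eq:deriv}, $P_jF_\varphi=F_{\varphi_j}$ with $\varphi_j$ bounded. By \eqref{eq:bch}, the measure $\exp_*(|\varphi_j|dX)$ is dominated by a sum of boundedly many left translates of $\exp_*(\varphi\,dX)$. Since $L^2(G/H)$ is unitary,
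$$\|P_jF_\varphi\|\le\|F^0_{|\varphi_j|}\|\le C\|F^0_\varphi\|\le2C\|F_\varphi\|.\qedhere$$
\end{proof}

\begin{definition}
Let $S\subset\fg^*$ be invariant. A sequence of pairs $(\pi,S)$ is \emph{matched} if, for every flat $b$,
$$\rho(\pi,b)\to0\iff\dist(b,S)\to0.$$
A family of pairs is matched if every sequence drawn from it is matched.
\end{definition}

Matching is preserved if we twist $\pi$ by a unitary character and translate $S$ accordingly. It has three further permanence properties.

\begin{proposition}\label{perm}
\begin{enumerate}[(a)]
\item If the pairs $(\sigma,\cO_\sigma)$, $\sigma\in\widehat H$, are matched, then so are the pairs $(\tau,\Osupp\tau)$.
\item Let $(\tau,S)$ be matched on a closed subgroup $H\subset G$, and let $b$ be flat on $\fg$. Suppose that, for $|X|_b$ bounded and $g\in G$ arbitrary, $e^{gX}\in H$ implies $gX\in\fh$. Then
$$\rho(\Ind_H^G\tau,b)\to0\iff\dist(b,G\cdot q^{-1}(S))\to0.$$
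\item Let $\iota\colon\fh\to\fg$ be a homomorphism such that the spectral radius of $\ad_\fg\iota(X)$ is at most $C$ times that of $\ad_\fh X$. If $(\pi,S)$ is matched, then so is $(\pi\circ\iota,\iota^*S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\varphi$ be the normalized indicator of the unit ball. Lemma \ref{basic}(b) says that the positive part of the self-adjoint operator $U(\varphi)$ has norm tending to one. This positive part comes from $C^*(H)$, so its norm in $\tau$ is the supremum of its norms over $\supp\tau$.

(b) Let $b_g$ be the restriction of $g^{-1}b$ to $\fh$. By the hypothesis and Lemma \ref{basic}, \eqref{eq:star} can be satisfied exactly when $\rho(\tau,b_g)\to0$. Moreover $\dist(b_g,S)=\dist(b,g\,q^{-1}(S))$.

(c) Let $b$ be flat on $\fh$. If the dual norm of $\xi|_{\ker\iota}$ does not tend to zero, then neither $\rho$ nor $\dist$ does. Otherwise we may assume that $\xi$ vanishes on $\ker\iota$ and pass to the quotient norm. So let $\fh\subset\fg$. Give $\fg/\fh$ the norm of Lemma \ref{small}(a), and identify it with a complement to $\fh$. Extend $\xi$ to $\fg$, and define boxes $b_u$ by $|X+Y|^2=|X|_b^2+u|Y|^2$, for $X\in\fh$ and $Y$ in the complement.

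Fix $n$ and let $u\to\infty$. Then $\dist(b_u,S)\to\dist(b,\iota^*S)$. Since $V^\infty$ is dense in the smooth vectors for $\fh$, also $\rho(\pi,b_u)\to\rho(\pi\circ\iota,b)$. The upper limit of $\kappa(b_u)$ is controlled by $\kappa(b)$ and the norm of the action on $\fg/\fh$. Hence $b_u$ is flat if $u$ grows fast enough with $n$, and (c) follows.
\end{proof}

\section{Boxes on a Semisimple Lie Algebra}\label{sec:geom}

From here through Section \ref{sec:ss}, $G$ is a fixed connected semisimple Lie group, possibly with infinite center. An element $g$ is called bounded if $\Ad(g)$ is. We identify $\fg^*$ with $\fg$ by the Killing form. A Cartan involution $\theta$ gives a decomposition $\fg=\mathfrak k+\mathfrak p$ and a norm $|\cdot|$. Let $o$ be the base point of $G/K$, and put $|X|_y=|g^{-1}X|$ for $y=gK$.

A triple $x=(y,\eta,r)$, with $y\in G/K$, $\eta\in\fg$, and $r\geq1$, defines a box with center $\eta$ and norm
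$$|X|_x^2=r\langle(r^2+A^*A)^{1/2}X,X\rangle_y,\qquad A=\ad\eta,$$
the adjoint being taken for $|\cdot|_y$. This construction is equivariant, and $|X|_x\ge r|X|_y$. Replacing $r$ by $\lambda r$, with $\lambda\ge1$, multiplies the norm by a factor between $\lambda^{1/2}$ and $\lambda$.

The form $\eta([X,Y])$ is represented by a skew operator with square $-A^*A$. Therefore
\begin{equation}\label{eq:dual}
(|[X,\eta]|_x^*)^2=r^{-1}\langle A^*A(r^2+A^*A)^{-1/2}X,X\rangle_y\ge\langle A^*A(r^2+A^*A)^{-1}X,X\rangle_y,
\end{equation}
and consequently
\begin{equation}\label{eq:split}
|[X,\eta]|_x^*\le r^{-1}|X|_x\le|[X,\eta]|_x^*+|X|_y.
\end{equation}

\begin{lemma}\label{boxes}
The following hold with constants depending only on $\fg$.
\begin{enumerate}[(a)]
\item $\kappa(x)\le C/r$.
\item If $|\eta'-\eta|_x^*\le t\le c$, then $\eta'=e^X(\eta+r\zeta)$ with $|X|_y+|\zeta|_y\le Ct$.
\item If also $\dist(y,y')\le t$ and $|\log(r'/r)|\le t$, then the norms of $x$ and $(y',\eta',r')$ agree up to a factor $e^{Ct}$.
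\end{enumerate}
\end{lemma}

\begin{proof}
The norm $r^{-1}|X|_x$ is the complex interpolation midpoint of $|X|_y$ and $(|X|_y^2+r^{-2}|AX|^2_y)^{1/2}$. The bracket is bounded for both norms, since $A$ is a derivation. Bilinear interpolation and \eqref{eq:split} give (a).

Consider $(X,\zeta)\mapsto e^X(\eta+r\zeta)-\eta$, with the norm $r^{-1}|X|_x+|\zeta|_y$ on the source and $|\cdot|_x^*$ on the target. By (a), its first two derivatives are bounded on the unit ball. The second inequality in \eqref{eq:split} says that the transpose of its differential at zero is bounded below. The inverse function theorem gives (b), with $r^{-1}|X|_x\le Ct$.

The two endpoint norms change by a factor $e^{O(t)}$ when $y$ moves by $t$, or when $\eta$ moves by $rt$ in the norm $|\cdot|_y$. The same then holds for their midpoint. By (a), $e^{\ad X}$ distorts $|\cdot|_x$ by $e^{O(t)}$. Now (b) and equivariance give (c).
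\end{proof}

For a unitary representation $\pi$, define
$$\Sigma_r(\pi)=\{\eta\in\fg:\rho(\pi,(o,\eta,r))\le1\}.$$
These sets increase with $r$. If $r$, $g$, and $\zeta$ are bounded, Lemma \ref{boxes}(c) shows that $g(\Sigma_r+\zeta)\subset\Sigma_{r'}$ for a bounded $r'$.

Call $s\in\fg$ \emph{normal} if $[s,\theta s]=0$. By a \emph{Levi subalgebra} $\fl$ we mean the centralizer of a normal element. Its center consists of normal elements. Let $R>0$, and suppose that $\eta$ has a conjugate, by a bounded element, of the form
$$\zeta+T\eta',\qquad\zeta\in\mathfrak z(\fl),\quad\eta'\in[\fl,\fl]\text{ bounded},$$
with $\fl$ a fixed Levi subalgebra. We distinguish two situations.
\begin{itemize}
\item $\eta$ is \emph{$R$-reduced} if $T=R$ and the eigenvalues of $\ad\zeta$ on $\fl^\perp$ have modulus $\gg R$.
\item $\eta$ has \emph{type $(\fl,\se)$} if $T\gg R$, these eigenvalues have modulus at least $cT$, and $\se=\lim\eta'$ is a nonzero nilpotent element.
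\end{itemize}

\begin{lemma}\label{normal}
Every sequence $\eta$ is $R$-reduced or has some type. More precisely, suppose $\eta$ lies in a Levi subalgebra $\fl_0$ and has component $\eta''$ in $[\fl_0,\fl_0]$. Suppose its eigenvalues on $\fl_0^\perp$ have modulus $\gg R$ and at least $c|\eta''|$. Then $\eta$ is $R$-reduced, or has type $(\fl_0,\lim\eta''/|\eta''|)$, or has a type $(\fl,\se)$ with $\dim\fl<\dim\fl_0$.
\end{lemma}

\begin{proof}
The first claim is the case $\fl_0=\fg$. If $|\eta''|=O(R)$, then $\eta$ is $R$-reduced. Otherwise put $T=|\eta''|$, and let $s+\se$ be the Jordan decomposition of $\lim\eta''/T$. If $s=0$, then $\eta$ has type $(\fl_0,\se)$.

If $s\neq0$, conjugate it within $\fl_0$ to a normal element, with centralizer $\fl_1\subsetneq\fl_0$. Since $\ad(s+\se)$ is invertible on $\fl_0/\fl_1$, elements of $\exp\fl_0$ tending to $1$ conjugate $\eta''$ into $\fl_1$. The eigenvalues on $\fl_0/\fl_1$ are comparable to $T$. So the hypothesis holds for $\fl_1$, and we repeat the argument.
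\end{proof}

\begin{lemma}\label{move}
Let $W$ be a centered, possibly degenerate, ellipsoid in the unit ball of $\fg$. Suppose
\begin{equation}\label{eq:trans}
|X|\le C\bigl(T^{-1}|[X,\eta]|+\sup_{w\in W}|w(X)|\bigr)\quad\text{for all }X\in\fg.
\end{equation}
If $\zeta=o(T)$, there are $g\to1$ with $g(\eta+\zeta)\in\eta+O(|\zeta|)W$. Condition \eqref{eq:trans} persists if $\eta$ is replaced by $g'(\eta+o(T))$ with $g'\to1$.
\end{lemma}

\begin{proof}
The last claim follows by applying \eqref{eq:trans} to $g'^{-1}X$. Consider the triples $(X,Z,w)$ with $Z=T^{-1}[X,\eta]$ and $w$ in the span of $W$, where $w$ is measured by the gauge of $W$. On this space the map
$$(X,Z,w)\mapsto\frac{e^{\ad X}-1}{\ad X}Z+e^{\ad X}w=T^{-1}\bigl(e^X(\eta+Tw)-\eta\bigr)$$
has bounded second derivatives near zero. By the dual of \eqref{eq:trans}, its differential $Z+w$ has a bounded right inverse. So it takes the value $\zeta/T$ at a triple of size $O(|\zeta|/T)$.
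\end{proof}

\begin{lemma}\label{eigen}
Let $\sigma$ be irreducible with infinitesimal character $i\lambda$. Let $\eta\in\Sigma_r(\sigma)$ with $r$ bounded, and let $R\to\infty$. Suppose $\eta=\zeta+O(R)$, where $\zeta$ is normal and commutes with $\eta$. Then the eigenvalues of $\ad\eta$ and $\ad\lambda$ can be paired so that the differences are $o(R)$.
\end{lemma}

\begin{proof}
Put $p_z(\xi)=\det(z-\ad\xi)$ and $x=(o,\eta,r)$. Fix $\epsilon>0$, and let $z$ have distance at least $\epsilon R$ from the spectrum of $\ad\eta$. Decomposing into the orthogonal eigenspaces of $\ad\zeta$ shows that $(z-\ad\eta)^{-1}=O(1/R)$. By invariance and Lemma \ref{boxes}(b), the polynomial $p_z/p_z(\eta)-1$ is $O(1/R)$ on $\{|\xi-\eta|_x^*\le c\}$. So its Taylor coefficients at $\eta$, in the norm $|\cdot|_x^*$, are $O(1/R)$.

Take $v$ as in the last claim of Lemma \ref{basic}, and let $j$ be the Jacobian of $\exp$. Duflo's form of the Harish-Chandra isomorphism \cite{Du1} gives
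$$p_z(\lambda)=p_z(\eta-i\partial_X)\bigl[j^{1/2}(X)(U(X)v,v)\bigr]_{X=0}.$$
The function in brackets equals one at zero and has bounded derivatives there. Thus $p_z(\lambda)=p_z(\eta)(1+O(1/R))$. Now apply Rouch\'e's theorem in $z$.
\end{proof}

\section{Representations of Semisimple Groups Part I}\label{sec:upper}

In this section we show that a localized vector gives rise to a point of $\Sigma_r(\pi)$ in a favorable position. Define nonnegative functions
$$\psi(y,\eta)=\log\det(1+A^*A),\qquad\phi(gK)=c_1\sum_{j=1}^d\log\|\Lambda^j\Ad(g^{-1})\|^2_{\mathrm{HS}},$$
where $c_1>0$ is small, and put $\Psi=\psi+\phi$.

Observe that $\det(1+A^*A)$ is the squared $y$-norm of the Pl\"ucker vector of the graph of $A$ in $\fg\oplus\fg$. Thus $\psi$ and $\phi$ are convex along geodesics in $G/K$, with bounded first and second derivatives. We also have $\phi(y)\ge c\dist(y,o)$, $|\phi(gy)-\phi(y)|\le C\dist(go,o)$, and $|\psi(y,\eta+\zeta)-\psi(y,\eta)|\le C|\zeta|_y$.

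\begin{lemma}\label{critical}
For suitable $c_1,\delta>0$ the following holds. If $y=gK$ and $|d_y\Psi(y,\eta/R)|\le\delta$, then $g^{-1}\eta$ is $R$-reduced and satisfies \eqref{eq:trans} with $T=R$ and $W=\{w:|w|^2+|gw|^2\le1\}$. Moreover, the set where $|d\phi|\le\delta$ is bounded.
\end{lemma}

\begin{proof}
The last claim follows from convexity and linear growth. For the others, rescale so that $R=1$, and put $\eta_0=g^{-1}\eta$. Let $\gamma_0$ be the limit of the unit Pl\"ucker vectors of the graphs of $\ad\eta_0$. For $j\geq1$, let $\gamma_j$ be the limit of the normalized operators $\Lambda^j\Ad(g^{-1})$, on which $G$ acts by left multiplication. For $Y\in\mathfrak p$, the derivative of $\Psi$ along $ge^{-tY}K$ tends to
\begin{equation}\label{eq:moment}
2\langle Y\gamma_0,\gamma_0\rangle+2c_1\sum_{j\ge1}\langle Y\gamma_j,\gamma_j\rangle.
\end{equation}

Suppose $\eta_0$ has type $(\fl,\se)$. We claim that $\gamma_0$ lies in the null cone. For this we may ignore the bounded conjugation. Take an $\mathfrak{sl}_2$-triple $(\se,\sh,\sff)$ in $\fl$, and grade $\fg$ by $\sh$. The limit $\Gamma$ of the graphs contains $(\se,0)$, $0\oplus\fl^\perp$, and $0\oplus[\se,\fl]$. Hence it contains $0\oplus\fg_j$ for all $j>0$. It is also Lagrangian for the Killing pairing between the two copies of $\fg$.

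The graded space $\Gamma'$ spanned by the lowest weight terms of elements of $\Gamma$ has the same properties. In particular $\dim\Gamma'_j+\dim\Gamma'_{-j}=2\dim\fg_j$. The lowest weight occurring in $\gamma_0$ is therefore
$$\sum_jj\dim\Gamma'_j=2\sum_{j>0}j(\dim\Gamma'_j-\dim\fg_j)\ge4,$$
which proves the claim. The unit vectors in the null cone form a compact set. By convexity, the functional $Y\mapsto\langle Y\gamma,\gamma\rangle$ is nonzero for each of them \cite{RS}. This contradicts the bound on \eqref{eq:moment} when $c_1$ and $\delta$ are small. By Lemma \ref{normal}, $\eta_0$ is reduced.

If no $\delta$ and $C$ gave \eqref{eq:trans}, there would be a sequence for which \eqref{eq:moment} vanishes, together with unit vectors $X=X'+o(1)$ such that $[X,\eta_0]\to0$ and $gX'\to0$. The limit of $X$, again called $X$, then annihilates every $\gamma_j$, $j\ge0$. Put $X^*=-\theta X$ and take $Y=[X,X^*]$ in \eqref{eq:moment}. Each inner product becomes $|X^*\gamma_j|^2$, so $X^*$ also annihilates every $\gamma_j$.

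By the singular value decomposition of $\Ad(g^{-1})$, there is a basis $v_1,\dots,v_d$ of $\fg$ such that $v_1\wedge\dots\wedge v_j$ lies in the image of $\gamma_j$ for each $j\geq1$. An element annihilating all $\gamma_j$ is strictly triangular in this basis. Thus the semisimple elements $X\pm X^*$ are nilpotent. Hence $X=0$, a contradiction.
\end{proof}

\begin{proposition}\label{descent}
There are $r_0$ and $C$, depending only on $\fg$, with the following property. Let $b$ be flat and small with center $\xi$, suppose $\rho(\pi,b)\to0$, and let $1\le R\le\infty$. Then there are $x=(y,\eta,r)$ with $r_0\le r\le2r_0$, and $\xi'\in\fg$, such that
$$\rho(\pi,x)\le1,\quad|d_y\Psi(y,\eta/(Rr))|\le\delta,\quad|\xi'-\xi|_b^*\to0,\quad|\xi'-\eta|_x^*\le C.$$
\end{proposition}

\begin{proof}
We choose a small $\epsilon$, then a large even $N$, then a large $r_0$. Give the set of triples with $r\ge r_0$ the invariant metric $dy^2+(|d\eta|_x^*)^2+(dr/r)^2$, and let $d'$ be its dimension. By Lemma \ref{boxes}, a ball $B(x,t)$ with $t\le1$ has volume comparable to $t^{d'}$, and $\Psi(y,\eta/(Rr))$ is Lipschitz. The constants depend only on $\fg$. Put
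$$m(x)=\epsilon\log r+\epsilon^2\Psi(y,\eta/(Rr)),\qquad(Jv)(x)=e^{-Nm(x)/2}D_x^{-N/2}v,$$
and write $\|v\|_x=\|(Jv)(x)\|$. With its maximal domain, $J$ is a closed injective operator from $V$ to $L^2(dx;V)$.

The domain contains $V^\infty$. Indeed, take a unit vector $X$ with $\eta(X)=|\eta|$, and expand $|\eta|^kv=(-i\,d\pi(X)-P_\eta(X))^kv$ with $k=2d$. Since $|X|_x^2\le Cr^2e^{C\dist(y,o)}(1+|\eta|)$, the estimate in the proof of Lemma \ref{calculus} gives
$$(D_x^{-N}v,v)\le(D_x^{-k}v,v)\le C_v\,r^{2k}e^{Ck\dist(y,o)}(1+|\eta|)^{-k}.$$
This is integrable against $e^{-Nm}dx$ when $N$ is large.

Every ingredient of $J$ except $\phi$ is equivariant, and $b$ is small. So Lemma \ref{change} applies, and gives smooth $v$ with $\|JP_jv\|=o(\|Jv\|)$, where the $P_j$ belong to $b$. By Fubini's theorem we can choose $x=(y,\eta,r)$ and rescale $v$ so that
\begin{equation}\label{eq:good}
\|v\|_x=1,\qquad\|P_jv\|_x\to0,\qquad\int_{B(x,1)}\|v\|_{x'}^2\,dx'\le C_1,
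\end{equation}
with $C_1$ depending only on $\fg$.

For $z\in\fg$ write $\|z\|=|z|_x^*$, and define
$$\Phi_z(x')=\log\bigl(1+(|\eta+z-\eta'|_{x'}^*)^2\bigr)+m(x').$$
This is Lipschitz in $x'$, uniformly in $z$. For $x'\in B(x,1)$, the operator $D_{x'}$ has the form $D_Q$ relative to the box $x$, with $Q$ in a fixed compact set. Apply Lemma \ref{calculus} to $u=(Jv)(x)$. If $r_0$ is large, we obtain a probability measure $\mu$ with
$$\iint_{B(x,1)}e^{N(\Phi_z(x)-\Phi_z(x'))}dx'\,d\mu(z)\le2C_1,\qquad(D_x^{-1}u,u)\ge\int\frac{d\mu(z)}{1+\|z\|^2}-\frac1{10}.$$
For $z$ in a set of measure at least $9/10$, the inner integral is at most $20C_1$. Restricting it to balls of radius $1/N$ gives, for these $z$ and large $N$,
$$\Phi_z(x')\ge\Phi_z(x)-CN^{-1}\log N\ge\Phi_z(x)-\epsilon^4\qquad\text{if }\dist(x,x')\le\tfrac12.$$
We test this inequality with four choices of $x'$, in turn.
\begin{enumerate}[(1)]
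\item Multiply $r$ by $e^{1/2}$. The logarithm drops by at least $c\min(1,\|z\|^2)$, and $m$ changes by $O(\epsilon)$. Hence $\|z\|^2=O(\epsilon)$.
\item Replace $\eta$ by $\eta+z$. The logarithm drops to zero, and $m$ changes by $O(\epsilon^2\|z\|)$. Hence $\|z\|=O(\epsilon^2)$.
\item If $r>2r_0$, divide $r$ by $e^{1/2}$. Then $\Phi_z$ drops by $\epsilon/2-O(\epsilon^2)$, which is impossible. Hence $r\le2r_0$.
\item Move $y$ by at most $1/2$. We find that $\Psi$ drops by at most $O(\epsilon^2)$. Its second derivatives are bounded, so $|d_y\Psi|=O(\epsilon)\le\delta$.
\end{enumerate}
By (2), $(D_x^{-1}u,u)\ge1/2$, and hence $\rho(\pi,x)\le1$.

Finally, apply $e^{-Nm(x)/2}D_x^{-N/2-1}$ to $(\eta-\xi)(X)v=P_\xi(X)v-P_\eta(X)v$. By \eqref{eq:good} and Lemma \ref{calculus}(a),
$$|(\eta-\xi)(X)|\le o(|X|_b)+C|X|_x.$$
The Hahn--Banach theorem now provides $\xi'$.
\end{proof}

\section{Representations of Semisimple Groups Part II}\label{sec:lower}

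We now construct localized vectors. We average a vector localized in one box over another box, and the task is to exclude cancellation.

\begin{lemma}\label{overlap}
Let $b$ be flat, with unit ball $E\subset\fg$ and center $\xi\in\Sigma_{r'}(\pi)$, where $r'$ is bounded. Let $r\to\infty$ and $k_1\to\infty$. Let $y_0,\dots,y_{k_1}\in G/K$ satisfy $\dist(y_k,y_{k+1})\le C$, and $y_k=o$ for each fixed $k$. Put
$$r_k=\max(r,2^k),\qquad x_k=(y_k,\xi,r_k),\qquad\|X\|_k=(2^kr_k)^{-1/2}|X|_{x_k},$$
and let $\cN_k$ be the unit ball of $\|\cdot\|_k$. Assume, uniformly in $k$ and $X$, that
\begin{enumerate}[(i)]
\item $\|X\|_{k_1}=o(|X|_b)$;
\item $|X|_{y_k}\le C|[X,\xi]|^*_{x_k}+o(r^{-1/2})|X|_b$;
\item $\cN_k\subset C2^{3k/4}\bigl(\cN_0+(E\cap\cN_k)\bigr)$.
\end{enumerate}
Then $\rho(\pi,b)\to0$.
\end{lemma}

\begin{proof}
The hypotheses survive a sufficiently slow unbounded dilation of $E$. So it suffices to show that $\rho(\pi,b)$ is bounded. Consecutive norms $\|\cdot\|_k$ are comparable. Lemma \ref{boxes}, \eqref{eq:split}, and (ii) give
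\begin{gather}
\|[X,Y]\|_k\le C(2^k/r_k)^{1/2}\|X\|_k\|Y\|_k,\label{eq:br}\\
2^{-k}\|[X,\xi]\|_k^*\le\|X\|_k\le C2^{-k}\|[X,\xi]\|_k^*+o(|X|_b).\label{eq:nondeg}
\end{gather}
By Lemma \ref{basic}, there is a smooth unit vector $w_0$ on which every word of fixed length in the operators $P_\xi(X)$, $X\in\cN_0$, is bounded. Let $w=\pi(e^Y)w_0$, where $Y$ is a centered Gaussian vector with covariance $L^2$ for the norm $\|\cdot\|_0$. The same words are bounded on $w$ by $Ce^{C\|Y\|_0}$.

Let $F$ be supported in $3E$, with bounded derivatives for $|\cdot|_b$. We estimate
$$I(F)=\mathbb E\int F(X)(U(X)w,w)\,dX.$$
Put $\nu(t)=\vol(E\cap t\cN_0)$, so that $\nu(\lambda t)\le\lambda^d\nu(t)$ for $\lambda\ge1$. Let $\chi_k(X)=\chi(\|X\|_k)$, where $0\le\chi\le1$ is a cutoff with small support, equal to one near zero. By (i), $1=\chi_m+\sum_{m<k\le k_1}(\chi_k-\chi_{k-1})$ on $3E$.

\emph{The terms with $k>m$.} On the support of the $k$th term, $\|X\|_k$ lies between two small constants. By \eqref{eq:br} and \eqref{eq:nondeg}, $\|e^X\xi-\xi\|_k^*$ is comparable to $2^k$ there, and the derivatives of $e^X\xi$ are $O(2^k)$. So there is a smooth function $Z(X)$, which is $O(2^{-k})$ in $\|\cdot\|_k$ with all its derivatives, such that $(e^X\xi-\xi)(Z(X))=1$. Then
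$$U(X)=P_\xi(Z)U(X)-U(X)P_\xi(e^{-X}Z).$$
Expand $Z$ and $e^{-X}Z$ in a $\|\cdot\|_k$-orthonormal basis, and split each basis vector according to (iii). Let the parts in $\cN_0$ act on the two vectors in the matrix coefficient. For the parts in $E\cap\cN_k$, use \eqref{eq:deriv} and integrate by parts. The coefficients in \eqref{eq:deriv} are bounded with all derivatives in the gauge of $E\cap\cN_k$, by \eqref{eq:br} and the flatness of $b$.

This writes the integral as $2^{-k/4}$ times a bounded number of integrals of the same form. Their amplitudes have bounded derivatives for $E\cap\cN_k$, and their vectors are words applied to $w$. We may therefore iterate. Since $\vol(E\cap\cN_k)\le C^k\nu(1)$, a fixed number of iterations bounds the $k$th term by $C_L2^{-k}\nu(1)$.

\emph{The central term.} For fixed $m$ we have $\|\cdot\|_m=2^{-m/2}\|\cdot\|_0$. By \eqref{eq:br}, the bracket is $o(1)$ for $\|\cdot\|_0$. So for bounded $\|X\|_0$ and $\|Y\|_0$,
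$$(U(X)w,w)=e^{-i\xi([Y,X])}(U(X)w_0,w_0)+o(1).$$
Also $(U(X)w_0,w_0)=1+O(\|X\|_0)$, with a constant independent of $L$ and $m$. Taking expectations,
\begin{equation}\label{eq:I}
I(F)=\int F\chi_m\,e^{-L^2(\|[X,\xi]\|_0^*)^2/2}\bigl(1+O(\|X\|_0)\bigr)dX+\bigl(O_L(2^{-m})+o(1)\bigr)\nu(1).
\end{equation}

Fix a nonzero test function $\varphi\ge0$ on $E$. By \eqref{eq:bch}, $\mathbb E\|U(\varphi)w\|^2=I(F)$, where $F$ tends smoothly to the autocorrelation of $\varphi$. This limit is nonnegative, and positive at zero. By \eqref{eq:nondeg}, the real part of the integral in \eqref{eq:I} is at least $(c-C/L)\nu(1/L)$. Fix $L$ large and then $m$ large. We obtain $\mathbb E\|U(\varphi)w\|^2\ge c\nu(1)$.

On the other hand $P_jU(\varphi)=U(\varphi_j)$, where $\varphi_j$ has bounded derivatives. So \eqref{eq:I} gives $\mathbb E\|P_jU(\varphi)w\|^2\le C\nu(1)$. Hence $\rho(\pi,b)$ is bounded.
\end{proof}

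\begin{proposition}\label{local}
There is $r_*\geq2r_0$, depending only on $\fg$, such that $\Sigma(\pi):=\Sigma_{r_*}(\pi)$ has the following properties.
\begin{enumerate}[(a)]
\item For flat small $b$, $\rho(\pi,b)\to0$ if and only if $\dist(b,\Sigma(\pi))\to0$.
\item For bounded $r$ and $g$, the set $g\Sigma_r(\pi)$ lies within bounded distance of $\Sigma(\pi)$.
\item If $S$ is invariant and at bounded Hausdorff distance from $\Sigma(\pi)$, then $(\pi,S)$ is matched.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\rho(\pi,b)\to0$, and apply Proposition \ref{descent} with $R=\infty$. By Lemma \ref{critical}, $y$ stays in a fixed compact set. Lemma \ref{boxes}(c) then gives $\xi'\in\Sigma_{r_*/2}(\pi)$ for a suitable $r_*$.

For the converse we may assume that the center of $b$ lies in $\Sigma(\pi)$. Use Lemma \ref{overlap} with all $y_k=o$. Condition (ii) holds if $r\to\infty$ slowly, because $b$ is small. Condition (i) holds once $2^{k_1}\ge r+\|\ad\xi\|$, and (iii) holds because $\cN_k\subset2^{k/2}\cN_0$. This proves (a). With Lemma \ref{small}(b) it gives (c).

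In (b) we may take $g=1$. Let $\eta\in\Sigma_r(\pi)$ and $R\to\infty$. The first paragraph applies to $b=(o,\eta,R)$. By Lemma \ref{boxes}(b), $e^X(\eta+o(R))\in\Sigma_{r_*/2}(\pi)$ with $X\to0$. Thus $\dist(\eta,\Sigma(\pi))=o(R)$ for every $R\to\infty$.
\end{proof}

The next result moves points of $\Sigma_r(\pi)$ by certain unbounded group elements.

\begin{proposition}\label{ascent}
Fix a Levi subalgebra $\fl$, an $\mathfrak{sl}_2$-triple $(\se,\sh,\sff)$ in $\fl$ with $\sh\in\mathfrak p$, and $c>0$. For sufficiently small $\epsilon>0$ the following holds. Let $T\to\infty$, $s\ge0$, and
$$\xi=\zeta+T(\se+z),\qquad\zeta\in\mathfrak z(\fl),\quad z\in\fl^{\sff},\quad|z|\le\epsilon,$$
where $\fl^{\sff}$ is the centralizer of $\sff$ in $\fl$. Suppose the eigenvalues of $\ad\zeta$ on $\fl^\perp$ have modulus at least $cTe^{2s}$. If $\xi\in\Sigma_{r'}(\pi)$ with $r'$ bounded, then $e^{s\sh}\xi\in\Sigma_{r''}(\pi)$ with $r''$ bounded.
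\end{proposition}

\begin{proof}
It suffices to show that $\rho(\pi,b)\to0$ for $b=(e^{-s\sh}o,\xi,r)$ whenever $r\to\infty$ and $r\le T^{1/2}$. Put $T_t=Te^{2t}$. The weights of $\sh$ on $\fl^{\sff}$ are nonpositive, so $e^{t\sh}\xi=\zeta+T_t(\se+z_t)$ with $|z_t|\le\epsilon$ for $t\ge0$.

We apply Lemma \ref{overlap}. Let $k_1$ be least with $2^{k_1}\ge T_s$. Let $y_k=e^{-t\sh}o$, where $t=t_k$ is the point of $[0,s]$ nearest to $\frac12\log(2^k/T)$. Then $r_k\le2T_t$. Condition (i) holds because $\|X\|_{k_1}\le|X|_b/r$.

For (ii), put $X'=e^{t\sh}X$. When $\epsilon$ is small, the inverse of $\ad(e^{t\sh}\xi)$ on $\fl^\perp$ is $O(1/T_t)$. By \eqref{eq:dual}, $|[X,\xi]|^*_{x_k}$ therefore controls both $|X'_{\fl^\perp}|$ and $|[\se+z_t,X'_\fl]|$. The component of $X'$ of nonnegative weight is at most $|e^{s\sh}X|\le|X|_b/r$. Since $\ad\se$ is injective on the negative weight spaces, (ii) follows for small $\epsilon$.

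If $2^k\le T$, condition (iii) holds as in the preceding proof. Otherwise $r_k=2^k$ is comparable to $T_t$. Decompose $\fg$ into joint eigenspaces of $\ad\sh$ and $|\ad\zeta|$, with eigenvalues $j\in\mathbb Z$ and $\alpha\ge0$. Since $\ad(e^{t\sh}\xi)=\ad\zeta+O(T_t)$, interpolation shows that $\|\cdot\|_k$ is equivalent to the orthogonal sum of the norms $e^{jt}(1+\alpha/T_t)^{1/2}|\cdot|$ on these spaces. On a summand with $j\ge0$,
$$\|X\|_0\le C(T+\alpha)^{1/2}|X|\le CT_t^{1/2}\|X\|_k.$$
On a summand with $j\le-1$, the function $t\mapsto e^{jt}(T_t+\alpha)^{1/2}$ is nonincreasing, so
$$|X|_b\le Cr^{1/2}e^{js}(T_s+\alpha)^{1/2}|X|\le C(rT_t)^{1/2}\|X\|_k\le CT_t^{3/4}\|X\|_k.$$
These two estimates give (iii).
\end{proof}

\section{The Orbits Attached to an Irreducible Representation}\label{sec:orbits}

\subsection{Semisimple Groups}\label{sec:ss}

\begin{proposition}\label{ss}
There is a constant $C$ such that every $\sigma\in\widehat G$ admits a finite union of orbits $\cO_\sigma$ within Hausdorff distance $C$ of $\Sigma(\sigma)$. If $i\lambda$ is the infinitesimal character of $\sigma$, we can arrange that the eigenvalues of $\ad\eta$, for $\eta\in\cO_\sigma$, pair with those of $\ad\lambda$ to within $C$. If $\lambda$ ranges over a bounded set, then $\WF(\sigma)$ is also at bounded Hausdorff distance from $\Sigma(\sigma)$.
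\end{proposition}

\begin{proof}
Take a sequence $\sigma$, and write $\Sigma=\Sigma(\sigma)$. Let $R\to\infty$ so slowly that every eigenvalue of $\ad\lambda$ is bounded or has modulus $\gg R$. It suffices to construct finite unions $S$ for which all the errors are $o(R)$.

Consider the pairs $(\fl,\zeta)$ allowed in the definition of an $R$-reduced element such that the eigenvalues of $\ad\zeta$ pair with those of $\ad\lambda$ up to $o(R)$. There are finitely many $K$-classes of $\theta$-stable Cartan subalgebras, and finitely many ways of assigning their roots to the eigenvalues of $\ad\lambda$. So, up to $K$-conjugacy and changes of $\zeta$ by $o(R)$, these pairs form a finite list $(\fl_j,\zeta_j)$. Put
$$S_j=\{\se\in[\fl_j,\fl_j]\text{ nilpotent}:\dist(\zeta_j+R\se,\Sigma)=o(R)\}.$$
This set is closed. By Proposition \ref{local}(b), it is invariant under the centralizer of $\zeta_j$, a group independent of $n$. Hence it is a cone and a finite union of nilpotent orbits. Let $S=\bigcup_jG\cdot(\zeta_j+S_j)$. It satisfies the condition on eigenvalues.

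\emph{Step 1: reduced elements.} Let $\eta=g(\zeta+R\eta')$ be $R$-reduced. If $\eta\in\Sigma$, Lemma \ref{eigen} shows that $\lim\eta'$ is nilpotent and that $(\fl,\zeta)$ is equivalent to a pair on our list. Thus $\dist(\eta,S)=o(R)$.

If instead $\eta\in S$, then the eigenvalues of $\ad\eta$ are zero or $\gg R$, so $\eta'$ is nilpotent. By uniqueness of the Jordan decomposition, $\zeta$ is conjugate to some $\zeta_j$. Conjugate normal elements are $K$-conjugate \cite{RS}, so we may assume $\zeta=\zeta_j$ and $\eta'\in S_j$. Since $S_j$ is closed, $\dist(\eta,\Sigma)=o(R)$.

\emph{Step 2: every $\xi\in\Sigma$ is within $o(R)$ of $S$.} Apply Proposition \ref{descent} to $b=(o,\xi,R)$, with the same $R$. We obtain $(gK,\eta,r)$ and $\xi'$. The element $g^{-1}\eta$ lies in $\Sigma$ and is $R$-reduced by Lemma \ref{critical}. By Step 1 it is within $o(R)$ of $S$.

Since $|\xi'-\eta|^*_{(gK,\eta,R)}\to0$, Lemma \ref{boxes}(b) gives $g^{-1}\xi'=g'(g^{-1}\eta+o(R))$ with $g'\to1$. So $g^{-1}\xi'$ is also within $o(R)$ of $S$, and it satisfies \eqref{eq:trans} with the ellipsoid $W$ of Lemma \ref{critical}. By Lemma \ref{move}, $S$ meets $g^{-1}\xi'+o(R)W$. As $gW$ lies in the unit ball, $\dist(\xi',S)=o(R)$. Finally $|\xi'-\xi|_b^*\to0$, so Lemma \ref{boxes}(b) gives $\dist(\xi,S)=o(R)$.

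\emph{Step 3: every $\xi\in S$ is within $o(R)$ of $\Sigma$.} This assertion is invariant under bounded conjugation. By Step 1 and Lemma \ref{normal}, we may assume that $\xi$ has a type $(\fl,\se)$. We argue by lexicographic induction on $(\dim\fl,\dim\fl^{\se})$.

After a conjugation there is a triple $(\se,\sh,\sff)$ with $\sh\in\mathfrak p$. The Slodowy slice is transverse to the orbit of $\se$, so we may assume
$$\xi=\zeta+T_1(\se+z_1),\qquad z_1\in[\fl,\fl]^{\sff},\quad z_1\to0.$$
Write $\xi_0=e^{-s\sh}\xi=\zeta+T(\se+z)$, where $T=T_1e^{-2s}$. Choose the largest $s\ge0$ with $T\ge R$ and $|z|\le\epsilon/2$, where $\epsilon$ is small as in Proposition \ref{ascent}.

If $T=O(R)$, then $\xi_0$ is $R$-reduced. Otherwise $|z|=\epsilon/2$, and Lemma \ref{normal} applies with $\fl_0=\fl$. It shows that $\xi_0$ is $R$-reduced or has a smaller type. Here we use that a nilpotent point of the slice other than $\se$ has an orbit of larger dimension. In every case, $\dist(\xi_0,\Sigma)=o(R)$.

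Since $\fl=[\fl,\se]\oplus\fl^{\sff}$, the element $\xi_0$ satisfies \eqref{eq:trans} with $W$ the unit ball of $\fl^{\sff}$. By Lemma \ref{move}, there is $z'\in\fl^{\sff}$ with $z'=o(R)$ and $\xi_0+z'\in\Sigma_{r'}(\sigma)$ for a bounded $r'$. Proposition \ref{ascent} gives $\xi+e^{s\sh}z'\in\Sigma_{r''}(\sigma)$ for a bounded $r''$. As $|e^{s\sh}z'|\le|z'|$, Proposition \ref{local}(b) completes Step 3.

If $\lambda$ is bounded, the only pair on our list is $(\fg,0)$, and $S$ is a closed cone. Apply Propositions \ref{local}(c) and \ref{criterion} to each $\sigma$ separately. We get $\WF(\sigma)=\AC(S)=S$, which proves the last claim.
\end{proof}

\subsection{Algebraic Groups}

Let $\mathfrak j$ be the Poisson algebra of polynomials of degree at most two on $\R^{2m}$, $m\ge0$. Weyl quantization defines a unitary representation $\omega$ of the corresponding simply connected group on $L^2(\R^m)$. Let $\Omega\subset\mathfrak j^*$ be the set of evaluations at points of $\R^{2m}$.

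\begin{lemma}\label{jacobi}
Let $\tau$ range over the irreducible unitary representations of a simply connected semisimple group with Lie algebra $\mathfrak s$. Then the pairs $(\tau\boxtimes\omega,\cO_\tau\times\Omega)$ are matched.
\end{lemma}

\begin{proof}
Regard $\mathfrak{sp}(2m+2,\R)$ as the quadratic forms on $\R^{2m+2}$. Its oscillator representation $\widetilde\omega$ is a sum of two irreducibles. As is well known, its wave front set is the set $\widetilde\Omega$ of evaluations, the closure of a minimal nilpotent orbit. The number $\rho^2$ is additive for outer tensor products and product boxes. Hence Propositions \ref{ss} and \ref{local} show that the pairs $(\tau\boxtimes\widetilde\omega,\cO_\tau\times\widetilde\Omega)$ are matched.

Put $(\delta_tp)(w)=t^2p(w/t)$ for $p\in\mathfrak j$. Viewing $t$ as one of the two new Darboux coordinates embeds $\mathfrak j$ in $\mathfrak{sp}(2m+2,\R)$. By Proposition \ref{perm}(c), the pairs
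$$\Bigl(\tau\boxtimes\int^\oplus_\R\omega\circ\delta_t\,dt,\ \ \cO_\tau\times\bigcup_t\delta_t^*\Omega\Bigr)$$
are matched on $\mathfrak s\oplus\mathfrak j$.

Let $b$ be flat, and let $Z\in\mathfrak j$ be the constant $1$. If $|\xi(Z)-1|/|Z|_b\not\to0$, then neither $\rho(\tau\boxtimes\omega,b)$ nor $\dist(b,\cO_\tau\times\Omega)$ tends to zero. So we may assume $\xi(Z)=1$. Add $u\,\eta(Z)^2$ to $(|\eta|_b^*)^2$. Since $Z$ is central, this does not increase the defect. On the piece indexed by $t$, it adds $u(t^2-1)^2$ to both $\rho^2$ and $\dist^2$. Both quantities are continuous in $t\ne0$. Moreover $\omega\circ\delta_{-1}\cong\omega$ and $\delta_{-1}^*\Omega=\Omega$. Letting $u$ grow fast enough with $n$ proves the lemma.
\end{proof}

\begin{proposition}\label{algebraic}
Fix $d$. To every irreducible unitary representation $\sigma$ of every real algebraic group $H$ of dimension at most $d$, one can attach a finite union of orbits $\cO_\sigma$ so that the family of all pairs $(\sigma,\cO_\sigma)$ is matched.
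\end{proposition}

\begin{proof}
Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $H$. We argue by induction on $d$, and prove in addition:
\begin{equation}\label{eq:scalar}
\text{if $X\in\mathfrak u$ acts by the scalar $ic$, then $\eta(X)=c$ for all $\eta\in\cO_\sigma$.}
\end{equation}
The restriction of $\sigma$ to the identity component is a finite sum of the conjugates of an irreducible $\sigma_0$, and we put $\cO_\sigma=H\cdot\cO_{\sigma_0}$. So we may assume $H$ connected. Let $\mathfrak u_0=\mathfrak u\cap\ker d\sigma$.

\emph{Case 1: some $H$-stable abelian ideal $\mathfrak a/\mathfrak u_0$ of $\mathfrak u/\mathfrak u_0$ does not act by scalars.} Enlarge $\mathfrak a$ to contain all elements of $\mathfrak u$ that act by scalars. The $H$-orbits in $(\mathfrak a/\mathfrak u_0)^*$ are locally closed. By Mackey's theorem \cite{Ma}, $\sigma=\Ind_{H_\beta}^H\sigma_1$, where $H_\beta$ is the stabilizer of some $\beta\in(\mathfrak a/\mathfrak u_0)^*$, $\sigma_1$ is irreducible, and $\mathfrak a$ acts in $\sigma_1$ by $i\beta$. The group $H_\beta$ is algebraic of smaller dimension. Put
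$$\cO_\sigma=H\cdot\{\eta\in\fh^*:\eta|_{\fh_\beta}\in\cO_{\sigma_1}\}.$$
By \eqref{eq:scalar}, each $\eta$ in braces restricts to $\beta$ on $\mathfrak a$. Hence $\exp(\mathfrak a)\eta=\eta+\fh_\beta^\perp$. So $\cO_\sigma$ is a finite union of orbits, and it satisfies \eqref{eq:scalar}.

If $\ad X$ has small eigenvalues, it is a polynomial in $e^{\ad X}-1$ without constant term. Then $e^X\in H_\beta$ implies $X\in\fh_\beta$. Thus Proposition \ref{perm}(b) applies to every flat sequence, and these pairs are matched.

\emph{Case 2: there is no such ideal.} Then every characteristic abelian ideal of $\mathfrak u/\mathfrak u_0$ has dimension at most one. So this algebra is zero or a Heisenberg algebra of dimension $2m+1$, $m\ge0$ \cite[4.6.2]{Di}. Let $\mathfrak s$ be the semisimple quotient of $\fh$.

In the Heisenberg case the center acts by nonzero scalars, and a Levi factor of $\fh$ preserves a complement to the center. This gives a homomorphism $\fh\to\mathfrak j$, which carries $\mathfrak u$ onto the polynomials of degree at most one and the Levi factor into the quadratic forms. We normalize it to respect the central character. By the Stone--von Neumann theorem,
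$$d\sigma=i\chi+d(\tau\boxtimes\omega)\circ\iota,\qquad\iota\colon\fh\to\mathfrak s\oplus\mathfrak j,$$
where $\tau$ is irreducible and $\chi$ is a real character of $\fh/\mathfrak u$. Put $\cO_\sigma=\chi+\iota^*(\cO_\tau\times\Omega)$.

The group $\exp\mathfrak u$ is transitive on $\Omega$, and the Levi factor fixes evaluation at $0$. So $\cO_\sigma$ is a finite union of orbits, and \eqref{eq:scalar} is clear. The modules $\mathfrak s$ and $\R^{2m}$ are subquotients of $\fh$. Hence Proposition \ref{perm}(c) applies, and Lemma \ref{jacobi} shows that these pairs are matched. We use here that only finitely many $\mathfrak s$ and $m$ occur. If $\mathfrak u=\mathfrak u_0$, the same argument works with $\mathfrak j$ omitted.
\end{proof}

For unipotent $H$, this recursion produces Kirillov's orbit. We can now prove Theorem \ref{main}.

\begin{proof}
Embed $G$ in $\operatorname{GL}(N,\R)$. By Chevalley's theorem, the Zariski closure of $H$ is the stabilizer of a line in a rational representation of $\operatorname{GL}(N)$. If $X$ has sufficiently small eigenvalues, its action in that representation is a polynomial in the action of $e^X$. Thus $e^X\in H$ implies $X\in\fh$. Conjugation does not change eigenvalues, so Proposition \ref{perm}(b) applies to $b_t(\xi)$ for any $t\to\infty$. With Propositions \ref{algebraic} and \ref{perm}(a), it gives
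$$\rho(\Ind_H^G\tau,b_t(\xi))\to0\iff t^{-1}\dist\bigl(t\xi,G\cdot q^{-1}(\Osupp\tau)\bigr)\to0.$$
Now apply Proposition \ref{criterion}.
\end{proof}

This proof shows that any matched choice of the $\cO_\sigma$ may be used in Theorem \ref{main}.

\section{Examples and Applications}

\subsection{Tempered Representations}

Let $H$ be the group of real points of a connected reductive group. Every irreducible tempered $\sigma$ has the form $\Ind_{MAN}^H(D\otimes e^{i\nu})$, where $D$ is a limit of discrete series of $M$ \cite[Chapter XIV]{Kn}. The Harish-Chandra parameter of $D$ is $i\lambda$, with $\lambda$ in the closure of an open Weyl chamber $\mathcal C$ that is part of the data.

\begin{proposition}\label{tempered}
For each such $\sigma$, choose a regular $\mu\in\mathcal C\times\mathfrak a^*$ with $|\mu-\lambda-\nu|\le1$ that agrees with $\lambda+\nu$ on the center of $\fh$. Then the pairs $(\sigma,H\cdot\mu)$ are matched. In particular, if $\lambda+\nu$ is regular, we may take $\cO_\sigma$ to be the Duflo--Rossmann orbit $H\cdot(\lambda+\nu)$.
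\end{proposition}

\begin{proof}
First consider a connected linear semisimple group $G$ with a compact Cartan subalgebra $\mathfrak t$, and its limits of discrete series $D_\lambda$, $\lambda\in\overline{\mathcal C}$. Let $\delta_G$ and $\delta_K$ be the half sums of the positive roots and of the positive compact roots. Put $\lambda'=\lambda+2m\delta_G$, for a large fixed integer $m$. We make three observations.

(1) \emph{For $\lambda_1,\lambda_2\in\mathcal C$, the Hausdorff distance between $G\lambda_1$ and $G\lambda_2$ is at most $|\lambda_1-\lambda_2|$.} The differential of the projection $G\cdot\mathcal C\to\mathcal C$ at $g\lambda_1$ has transpose $Y\mapsto gY$, and $|gY|\ge|Y|$ for $Y\in\mathfrak t$. So a segment in $\mathcal C$ lifts, from any starting point, to a path of no greater length.

(2) \emph{$\Sigma(D_\lambda)$ and $\Sigma(D_{\lambda'})$ are at bounded Hausdorff distance.} Let $F$ be the finite dimensional representation of highest weight $2m\delta_G$. By construction, $D_\lambda$ is a direct summand of $D_{\lambda'}\otimes F^*$ as a Harish-Chandra module \cite[Chapter XII]{Kn}. By adjunction, $D_{\lambda'}$ embeds in $D_\lambda\otimes F$. The closures of the two embeddings are closed injective intertwining operators between the Hilbert spaces. For a flat small box, $F(e^X)\to1$ on the unit ball. So Lemma \ref{change} shows that $\rho(D_\lambda,b)\to0$ if and only if $\rho(D_{\lambda'},b)\to0$. Apply this to the boxes $(o,\eta,r)$ with $r\to\infty$, and use Proposition \ref{local}(b).

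(3) \emph{Every orbit in $\cO_{D_{\lambda'}}$ passes through a point of $\mathcal C$ at bounded distance from $\lambda'$.} The bounds below are independent of $m$. For large $m$, the eigenvalue condition in Proposition \ref{ss} shows that the orbit is regular semisimple and that no root takes a real value on it. So it contains a point $\eta\in\mathfrak t$ that is dominant for $K$, and
$$\sum_{\alpha>0}|\langle\alpha,\eta\rangle|=2\langle\delta_G,\lambda'\rangle+O(1).$$
The box $(o,\eta,r)$ restricts to the analogous box on $\mathfrak k$. Hence $\eta$ lies in $\Sigma_r$ of some $K$-type, with $r$ bounded. Let $\beta$ be its highest weight. Restriction to $\mathfrak t$ shows that $\eta$ is within $O(1)$ of a weight of this $K$-type. The proof of Lemma \ref{eigen} applies equally to $\mathfrak k$, and gives $\langle\delta_K,\eta-\beta\rangle=O(1)$. Together these give $\eta=\beta+O(1)$.

By Blattner's formula \cite{HS}, $\beta=\lambda'+\delta_G-2\delta_K+\sum_{\alpha>0}n_\alpha\alpha$ with $n_\alpha\ge0$. Since $2\langle\delta_G,\eta\rangle\le\sum_{\alpha>0}|\langle\alpha,\eta\rangle|$, the $n_\alpha$ are bounded. So $\eta=\lambda'+O(1)$, and this lies in $\mathcal C$ when $m$ is large.

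By these observations and Proposition \ref{local}(c), $D_\lambda$ is matched with $G\lambda_1$ for any $\lambda_1\in\mathcal C$ at bounded distance from $\lambda$.

Now apply this to $[\mathfrak m,\mathfrak m]$. Pull back to the parabolic subgroup and induce, using Proposition \ref{perm}(c) and (b). The hypothesis of (b) holds for all flat boxes, since a parabolic subalgebra is its own normalizer. We find that $\sigma$ is matched with $K\cdot(M\mu'+\mathfrak n)$. Here $\mu'$ equals $\mu$ on $[\mathfrak m,\mathfrak m]$ and equals $\lambda+\nu$ on the center of $\mathfrak m+\mathfrak a$. This set differs from $K\cdot(M\mu+\mathfrak n)=H\mu$ by bounded displacements that vanish on the center of $\fh$. By Lemma \ref{small}(b), applied to the quotient norm on $\fh/\mathfrak z(\fh)$, such displacements do not affect matching.
\end{proof}

\subsection{Induction from Reductive Subgroups}

We prove Corollary \ref{equality}.

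\begin{proof}
By Proposition \ref{ss}, $\cO_\sigma$ is at uniformly bounded Hausdorff distance from $\WF(\sigma)$ for $\sigma\in\supp\tau$. Only finitely many cones $\WF(\sigma)$ occur. So $\Osupp\tau$ is at finite Hausdorff distance from its asymptotic cone, which is $\WF(\tau)$.

Let $b$ be the restriction to $\fh$ of a conjugate of $b_t(\xi)$, where $t\to\infty$. The elements of its unit ball have eigenvalues $o(1)$ in a faithful representation of $G$. Their central components are therefore $o(1)$. By Lemma \ref{small}(b), an $H$-conjugate of $b$ is small. Hence $\dist(b,\Osupp\tau)\to0$ if and only if $\dist(b,\WF(\tau))\to0$. So we may replace $\Osupp\tau$ by $\WF(\tau)$ in Theorem \ref{main}. The asymptotic cone of a cone is its closure, and the corollary follows.
\end{proof}

\subsection{Whittaker Induction for $\operatorname{SL}(2,\R)$}

Identify $\fg^*$ with the matrices $\left(\begin{smallmatrix}x&y-z\\y+z&-x\end{smallmatrix}\right)$ by the trace form. Let $N$ be the upper unipotent subgroup, and let $\chi$ be the character for which $q^{-1}(\cO_\chi)$ is the plane $y+z=1$. This plane meets exactly the orbits in the region $z>-\sqrt{x^2+y^2}$. So
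$$\WF(\Ind_N^G\chi)=\{z\ge-\sqrt{x^2+y^2}\}.$$
The right side of \eqref{eq:HHO1} is only $\{|z|\le\sqrt{x^2+y^2}\}$. This accounts for the strict inclusion observed in \cite{HW}: the asymptotic cone must be taken after the orbits have been induced.

\subsection{Nonalgebraic Subgroups}\label{sec:nonalg}

For trivial $\tau$, the condition in Theorem \ref{general} forces the restriction of $\xi$ to $\Ad(g_n)\fh$ to tend to zero. Together with \eqref{eq:HHO1}, this gives
$$\WF(L^2(G/H))=\SSp(L^2(G/H))=\overline{\Ad^*(G)\cdot(\fg/\fh)^*}$$
for every closed subgroup of every Lie group, whether or not $G/H$ has an invariant density.

For other $\tau$, the components of $H$ matter. Let $G=\R_{>0}\ltimes\R^2$, with the action by dilations. Let $H=\R\times\mathbb Z\subset\R^2$ and $\tau(x,k)=e^{ix}$. Then $\Ind_H^{\R^2}\tau$ is the sum of the characters with frequencies $(1,2\pi j)$, $j\in\mathbb Z$. Apply Theorem \ref{main} to $\R^2\subset G$. It shows that $\WF(\Ind_H^G\tau)$ consists of the $\xi$ whose restriction to $\R^2$ lies in the closure of the union of the rays through these points. The restriction $(1,0)$ occurs, and $(1,1)$ does not.

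On the other hand, $\fh$ is an ideal. So every set of the form $\AC(\Ad^*(G)\cdot q^{-1}(S))$ is invariant under translation by $(\fg/\fh)^*$. Hence no choice of the $\cO_\sigma$ extends Theorem \ref{main} to all closed subgroups. We do not address whether it extends to all connected ones.

\end{document}
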